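\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\wtW}{\widetilde{W}}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\diam}{diam}

\title[Limit sets of almost full dimension]{Complex hyperbolic Kleinian groups with limit sets of almost full dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
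	We construct finitely generated discrete subgroups of $PU(2, 1)$
	whose limit sets have Hausdorff dimension less than,
	but arbitrarily close to, that of the whole sphere.
	Their critical exponents also tend to the maximal value.
	Hence Corlette's gap phenomenon fails for the finitely generated groups
	that uniformize spherical CR three-manifolds.
	The proof uses a $\CAT(0)$ metric on a ball quotient
	and towers of branched double covers.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}

A basic question on Kleinian groups is how large a limit set can be
when it is not the whole sphere.
Sullivan~\cite{Sul81} has found groups acting on the real hyperbolic three-space
whose limit sets have dimension less than and arbitrarily close to two.
In the quaternionic and octonionic hyperbolic spaces,
Corlette~\cite{Cor90} has discovered a gap:
the critical exponent of a discrete group is either maximal or smaller than the maximum by at least two.
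The same gap holds for the Hausdorff dimension of the limit set of a geometrically finite group~\cite{CI99}.
It reflects Kazhdan's property (T),
which $PU(n + 1, 1)$ does not have.

In the complex hyperbolic case,
this is also a question in CR geometry.
A torsion-free discrete subgroup $\Gamma$ of $PU(n + 1, 1)$
with limit set $\Lambda_{\Gamma} \neq S^{2 n + 1}$
uniformizes the spherical CR manifold $M_{\Gamma} = (S^{2 n + 1} \setminus \Lambda_{\Gamma}) / \Gamma$,
and its critical exponent $\delta_{\Gamma} \in [0, 2 n + 2]$ controls the geometry of $M_{\Gamma}$.
The scalar curvature of the canonical contact form of Nayatani, Yue, and Wang~\cite{Nay99,Yue99,Wan03}
is a non-negative multiple of $n - \delta_{\Gamma}$.
Dey and Kapovich~\cite{DK20} have shown that
a convex cocompact ball quotient with $\delta_{\Gamma} < 2$ is Stein.
Takeuchi~\cite{Tak23} has obtained vanishing theorems for the Kohn-Rossi cohomology of $M_{\Gamma}$
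in the range $\delta_{\Gamma} < n$,
and has asked what happens beyond it.

At the upper end of the range,
the first problem is which values occur at all.
Yue~\cite{Yue99} has conjectured that $\delta_{\Gamma} \leq 2 n + 1$
for convex cocompact groups other than lattices;
see also \cite{Kap22}.
Bowen~\cite{Bow15} has proved that some gap exists for groups with small middle homology,
free groups for example.
On the other hand,
Dey and Liu~\cite{DL24} have used holomorphic maps from ball quotients to curves
to construct discrete subgroups of $PU(2, 1)$ and $PU(3, 1)$
with critical exponents less than and arbitrarily close to the maximum.
The groups obtained in this way contain an infinite normal subgroup of a lattice.
Their limit set is therefore the whole sphere,
and they uniformize no CR manifold.

In this paper we show that there is no gap in $PU(2, 1)$
even for finitely generated groups with a non-empty domain of discontinuity,
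neither for the critical exponent nor for the dimension of the limit set.
Hausdorff dimensions are taken with respect to the Carnot distance,
so that $\dim_{H} S^{3} = 4$.

\begin{theorem}
\label{thm:no-gap}
	For every $\varepsilon > 0$,
	there exists a finitely generated torsion-free discrete subgroup $\Gamma$ of $PU(2, 1)$ such that
	\begin{equation*}
		4 - \varepsilon < \delta_{\Gamma} \leq \dim_{H} \Lambda_{\Gamma} < 4.
	\end{equation*}
	In particular,
	the domain of discontinuity of $\Gamma$ has full measure in $S^{3}$.
\end{theorem}

Our groups are explicit subgroups of one lattice,
and their limit sets have holes in every position allowed by this lattice.
Theorem~\ref{thm:no-gap} is a consequence of the following more precise statement.

\begin{theorem}
\label{thm:holes}
	There exist a lattice $G_{0}$ in $PU(2, 1)$, a constant $C > 0$,
	and finitely generated torsion-free subgroups $\Gamma_{R}$ $(R = 1, 2, \dots)$ of $G_{0}$
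	with the following properties:
	\begin{enumerate}
		\item $\delta_{\Gamma_{R}} \geq 4 - C R^{- 2}$;
		\item for each $R$,
			there are non-empty open subsets $O_{1}, \dots, O_{6}$ of $S^{3}$ such that,
			for every $g \in G_{0}$,
			at least one of $g O_{1}, \dots, g O_{6}$ is disjoint from $\Lambda_{\Gamma_{R}}$.
	\end{enumerate}
\end{theorem}

If finite generation is dropped,
the value four is attained by a group with a non-empty domain of discontinuity
(Proposition~\ref{prop:exponent-four}).
We do not know whether the groups $\Gamma_{R}$ are geometrically finite,
and they contain parabolic elements.
Thus our results make no assertion about Yue's conjecture itself.
They are also confined to complex dimension two.

Let us explain the construction.
A lattice of Deligne and Mostow~\cite{DM86} presents the ball as a branched cover of $\bbC^{2}$ minus a discrete set,
ramified along a periodic line arrangement.
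Up to finite index,
$\Gamma_{R}$ is the stabilizer of a component $\wtW$ of the preimage of the bidisk of radius $R$.
Property (1) comes from the amenability of the period lattice.
The difficulty is (2),
since every neighborhood of a boundary point of the ball is mapped onto a dense subset of $\bbC^{2}$.
We pull back the flat metric of $\bbC^{2}$ and obtain a $\CAT(0)$ space in which each cusp is a point with unbounded link.
We then show that $\wtW$ subtends a bounded angle at many of these points.
For this purpose we straighten a given geodesic by a tower of double covers,
each branched along a single convex curve that avoids $\wtW$.
Non-positive curvature of branched covers is due to Gromov~\cite{Gro87}, Charney and Davis~\cite{CD93}, and Allcock~\cite{All00},
and Panov~\cite{Pan11} has applied polyhedral $\CAT(0)$ metrics to line arrangements.

The rest of the paper is arranged as follows.
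Section~\ref{section:complex-hyperbolic-geometry} collects facts on complex hyperbolic geometry
and gives a criterion for a closed set to have dimension less than four.
In Section~\ref{section:ball-quotient},
we introduce the ball quotient and its flat metric.
Section~\ref{section:towers} deals with towers of double covers,
and Section~\ref{section:angles} contains the angle estimates.
We prove the main theorems in Section~\ref{section:proof-of-main-theorems}
and close with some remarks in Section~\ref{section:concluding-remarks}.

\medskip

\noindent
\emph{Notation.}
We write $B$ for the unit ball in $\bbC^{2}$.
The Laplacian $\Delta$ is non-negative.

\section{Complex hyperbolic geometry}
\label{section:complex-hyperbolic-geometry}

\subsection{Critical exponent and spectrum}

We give $B$ the complex hyperbolic metric with sectional curvature in $[- 4, - 1]$,
and denote its distance by $d_{B}$.
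The Carnot distance on $S^{3}$ is comparable to $\lvert 1 - \zeta \cdot \overline{\zeta'} \rvert^{1 / 2}$.
For $z \in B$ and $\zeta \in S^{3}$,
set
\begin{equation*}
	P(z, \zeta) = \frac{(1 - \lvert z \rvert^{2})^{1 / 2}}{\lvert 1 - z \cdot \overline{\zeta} \rvert}.
\end{equation*}
Since $- \log P(\cdot, \zeta)$ is a Busemann function,
we have
\begin{equation}
\label{eq:Poisson}
	\Delta P(\cdot, \zeta)^{s} = s (4 - s) P(\cdot, \zeta)^{s},
	\qquad
	P(g z, g \zeta) = \frac{P(z, \zeta)}{P(g^{- 1} 0, \zeta)}
	\quad (g \in PU(2, 1)).
\end{equation}

Let $\Gamma$ be a torsion-free discrete subgroup of $PU(2, 1)$.
Its \emph{critical exponent} $\delta_{\Gamma}$ is the abscissa of convergence of
$\sum_{g \in \Gamma} e^{- s d_{B}(0, g 0)}$.
If $\Gamma$ is non-elementary,
then $\delta_{\Gamma}$ is the Hausdorff dimension of the conical limit set~\cite{Pau97,CI99}.
In particular,
\begin{equation}
\label{eq:delta-and-dimension}
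	\delta_{\Gamma} \leq \dim_{H} \Lambda_{\Gamma}.
\end{equation}
The bottom $\lambda_{0}(\Gamma)$ of the spectrum of $\Delta$ on $B / \Gamma$ satisfies
\begin{equation}
\label{eq:bottom-of-spectrum}
	\lambda_{0}(\Gamma) \geq s (4 - s) \qquad \text{for all $s > \delta_{\Gamma}$};
\end{equation}
see \cite[Section 4]{Cor90}.
We need this only when there is a point $\zeta \in S^{3} \setminus \Lambda_{\Gamma}$.
In that case it holds because $\sum_{g \in \Gamma} P(g z, \zeta)^{s}$ is a positive invariant eigenfunction.

\subsection{Sets with many holes}

It is classical that porous sets do not have full dimension.
We need a version with no hypothesis deep inside the cusps of a lattice.
The weight $u$ in the proof is a height function of the kind used by Eskin and Margulis~\cite{EM04}.

\begin{proposition}
\label{prop:dimension}
	Let $G_{0}$ be a lattice in $PU(2, 1)$ and $E \subset S^{3}$ a closed set.
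	Assume that there are non-empty open sets $O_{1}, \dots, O_{m} \subset S^{3}$ such that,
	for every $g \in G_{0}$,
	some $g O_{j}$ is disjoint from $E$.
	Then $\dim_{H} E < 4$.
\end{proposition}

\begin{proof}
	Take a $G_{0}$-invariant family of disjoint horoballs with cocompact complement.
	After shrinking them,
	we find a smooth $G_{0}$-invariant function $u \geq 1$ on $B$
	which on each horoball is a multiple of $P(\cdot, \zeta)^{2}$,
	where $\zeta$ is its center.
	Then $\Delta u = 4 u$ on the horoballs.

	Suppose that $\dim_{H} E = 4$.
	Choose $3 < s_{l} < t_{l} < 4$ with $s_{l} \to 4$
	and $\lambda_{l} = s_{l} (4 - s_{l}) < 1$.
	By Frostman's lemma~\cite[Theorem 8.17]{Mat95},
	$E$ carries a probability measure $\mu_{l}$ which gives mass $O(r^{t_{l}})$ to balls of radius $r$.
	Set
	\begin{equation*}
		\varphi_{l}(z) = \int_{E} P(z, \zeta)^{s_{l}} \, d \mu_{l}(\zeta).
	\end{equation*}
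	Write $\rho^{2} = 1 - \lvert z \rvert^{2}$.
	Decomposing $S^{3}$ into dyadic annuli around $z / \lvert z \rvert$,
	we see that $\varphi_{l}(z)$ is at most a constant times
	$\rho^{s_{l}} \sum_{k \geq 0} (2^{k} \rho)^{t_{l} - 2 s_{l}} = O(\rho^{t_{l} - s_{l}})$.
	Hence $\varphi_{l} / (1 + \lambda_{l} u)$ tends to zero at infinity
	and attains its maximum $M_{l} > 0$ at some point $z_{l}$.
	At this point,
	\begin{equation*}
		0
		\leq \Delta \bigl(\varphi_{l} - M_{l} (1 + \lambda_{l} u)\bigr)
		= M_{l} \lambda_{l} (1 + \lambda_{l} u - \Delta u).
	\end{equation*}
	Since $1 + \lambda_{l} u < 4 u$,
	the point $z_{l}$ lies outside the horoballs.

	Passing to a subsequence,
	we can write $z_{l} = g_{l} w_{l}$ with $g_{l} \in G_{0}$ and $w_{l} \to w \in B$,
	and we may assume that $g_{l} O_{j} \cap E = \emptyset$ for a fixed $j$.
	By \eqref{eq:Poisson},
	\begin{equation*}
		\psi_{l}
		= \frac{\varphi_{l} \circ g_{l}}{\varphi_{l}(z_{l})}
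		= \int P(\cdot, \zeta)^{s_{l}} \, d \nu_{l}(\zeta)
	\end{equation*}
	for a measure $\nu_{l}$ on $S^{3} \setminus O_{j}$.
	We have $\psi_{l}(w_{l}) = 1$ and $\psi_{l} \leq 1 + \lambda_{l} u$.
	The masses of $\nu_{l}$ are therefore bounded,
	and a subsequence converges weakly to a measure $\nu$ on $S^{3} \setminus O_{j}$.
	The harmonic function $\psi = \int P(\cdot, \zeta)^{4} \, d \nu(\zeta)$
	satisfies $\psi \leq 1$ and $\psi(w) = 1$,
	so it is identically one.
	However,
	$\psi$ tends to zero at the points of $O_{j}$,
	which is a contradiction.
\end{proof}

\section{A ball quotient and its flat metric}
\label{section:ball-quotient}

\subsection{A periodic line arrangement}

Set $\Theta = \{1 / 2, i / 2\} + \bbZ[i]$.
We consider three families of complex lines in $\bbC^{2}$ with coordinates $(x, y)$:
\begin{align*}
	\calL_{1} &\colon \quad x = a \ \text{ or } \ y = a && (a \in \Theta), \\
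	\calL_{2} &\colon \quad y = \pm x + a && (a \in \bbZ[i]), \\
	\calL_{3} &\colon \quad y = \pm i x + a && (a \in \bbZ[i]).
\end{align*}
Let $V$ be the set of points lying on more than one line.
It consists of $\Theta \times \Theta$ and of the points with
$x, y \in (1 + i)^{- 1} \bbZ[i]$ and $x - y \in \bbZ[i]$.
Exactly four lines pass through each point of $V$,
two from a family $\calL_{j}$ and two from another family $\calL_{k}$.
We then say that the point has \emph{type $(j, k)$}.
For example,
the points $(1 / 2, 1 / 2) + \bbZ[i]^{2}$ have type $(1, 2)$.
Two intersecting lines are orthogonal if they belong to the same family,
and make the angle $\pi / 4$ otherwise.

The following is the case $\mu = (1 / 2, 1 / 2, 1 / 2, 1 / 4, 1 / 4)$ of the theorem of Deligne and Mostow.

\begin{theorem}[{\cite[Sections 10 and 11]{DM86}, \cite{Thu98}}]
\label{thm:DM}
	Let $a_{1}, a_{2}, a_{3} \in \bbP^{1}$ be distinct points.
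	Consider the orbifold whose underlying space is
	$\bbP^{1} \times \bbP^{1}$ minus the three points $(a_{j}, a_{j})$,
	with order four along the curves $\{a_{j}\} \times \bbP^{1}$ and $\bbP^{1} \times \{a_{j}\}$
	and order two along the diagonal.
	It is isomorphic to the quotient of $B$ by a non-uniform lattice in $PU(2, 1)$.
\end{theorem}

The quotient of $\bbC$ by the group of maps $x \mapsto i^{k} x + a$ $(a \in \bbZ[i])$ is $\bbP^{1}$.
The quotient map has three branch values $a_{1}, a_{2}, a_{3}$,
of orders $4$, $4$, $2$,
and $\Theta$ is the preimage of $a_{3}$.
Pulling back the orbifold in Theorem~\ref{thm:DM},
we obtain $\bbC^{2} \setminus V$ with order two along all the lines of $\calL_{1} \cup \calL_{2} \cup \calL_{3}$.
Its universal orbifold cover is a holomorphic map
\begin{equation*}
	\Phi \colon B \to \bbC^{2} \setminus V.
\end{equation*}
Let $G$ be the deck group of $\Phi$,
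and let $G_{0}$ be the group of all lifts of the translations by $\bbZ[i]^{2}$.
Then $G_{0}$ has finite index in the lattice of Theorem~\ref{thm:DM},
and $G_{0} / G \cong \bbZ[i]^{2}$.

Let $\Sigma$ be the universal orbifold cover of $\bbC$ with order two at the points of $\Theta$.
As a Riemann surface,
$\Sigma$ is the unit disk,
and a cocompact Fuchsian group acts on it covering the translations by $\bbZ[i]$.
Hence $\Sigma \to \bbC$ is Lipschitz for the Poincar\'e metric.
Both coordinates of $\Phi$ lift to holomorphic maps $B \to \Sigma$,
so the Schwarz lemma shows that
\begin{equation}
\label{eq:Lipschitz}
	\text{$\Phi$ is Lipschitz from $(B, d_{B})$ to the Euclidean space $\bbC^{2}$.}
\end{equation}

\subsection{Branched covers}

Let $Y$ be the complement in $\bbC^{2}$ of all the lines.
By a \emph{branched cover} we mean the metric completion of a connected covering space of $Y$,
with the length metric pulled back from $\bbC^{2}$.
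Fix a $\bbZ[i]^{2}$-periodic linear triangulation of $\bbC^{2}$ in which all the lines are subcomplexes.
Every branched cover is then a Euclidean complex,
not necessarily locally finite,
built from one finite list of simplices.
We write $d$ for its distance.
The space of directions $\Lk(v)$ at a point $v$ carries its length metric,
also denoted by $d$,
whose values may exceed $\pi$.
We use the following standard facts; see \cite[Chapters I.7, II.1, II.4, and II.5]{BH99}.

\begin{enumerate}
	\item[(P1)] A geodesic segment is a finite union of segments contained in simplices,
		and their number is bounded in terms of its length.
		Hence the distances between $0$-simplices,
		in all branched covers together,
		take only finitely many values in any bounded interval.
	\item[(P2)] A simply connected branched cover is $\CAT(0)$ if and only if all its links are $\CAT(1)$.
		In a $\CAT(0)$ space,
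		local geodesics are geodesics,
		and a local isometric embedding of a complete connected length space
		is an isometric embedding with convex image.
	\item[(P3)] In the $\CAT(0)$ case,
		let $\xi_{v}(p) \in \Lk(v)$ be the initial direction of the geodesic $[v, p]$.
		Then $v \in [p, q]$ if and only if $d(\xi_{v}(p), \xi_{v}(q)) \geq \pi$.
		In particular,
		the directions from $v$ to a convex set not containing $v$ are less than $\pi$ apart.
	\item[(P4)] A map between branched covers over $\bbC^{2}$ preserves the lengths of paths,
		and so do the induced maps of links.
		These maps do not increase distances,
		and any lift of a geodesic is a geodesic.
\end{enumerate}

We also need the following result.

\begin{theorem}[{\cite[Section 4.4]{Gro87}, \cite{All00}}]
\label{thm:Gromov}
	Let $D$ be a closed convex subset of a complete $\CAT(0)$ space $Z$.
	Let $Z' \to Z$ be a connected branched covering which is a covering over $Z \setminus D$
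	and a homeomorphism over $D$.
	Then $Z'$ is $\CAT(0)$ with the induced length metric.
\end{theorem}

For $k = 1, 2, 3$,
let $X_{k}$ be the branched cover corresponding to the normal subgroup of $\pi_{1}(Y)$
generated by the squares of the meridians of the lines in $\calL_{j}$ for $j \leq k$
and the meridians of the lines in $\calL_{j}$ for $j > k$.
These generators are null-homotopic in $X_{k}$,
so $X_{k}$ is simply connected.
There are natural maps
\begin{equation*}
	X_{3} \to X_{2} \to X_{1} \to \bbC^{2}.
\end{equation*}
We have $X_{1} = \Sigma \times \Sigma$,
where $\Sigma$ now carries the flat metric with cone angles $4 \pi$.
In particular,
$X_{1}$ is $\CAT(0)$.
The space $X_{3}$ is the union of $B$ and the discrete set of points over $V$.
The group $G_{0}$ acts on it isometrically and cocompactly.

\section{Towers of double covers}
\label{section:towers}

In this section we fix $k \in \{2, 3\}$
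and study branched covers $Z$ equipped with maps $X_{k} \to Z \to X_{k - 1}$ factoring the natural one.
All the statements are proved first for $k = 2$ and then for $k = 3$.
We write $q_{Z}$ for the image in $Z$ of a point or a direction $q$ of $X_{k}$.

\subsection{Admissible covers}

Consider the set of points of $Z$ which lie over a line of $\calL_{k}$ but not over $V$,
and at which $Z \to \bbC^{2}$ is locally injective.
A \emph{mirror} of $Z$ is the closure of a connected component of this set.
Away from the mirrors and the points over $V$,
the map $X_{k} \to Z$ is a covering.

\begin{definition}
\label{def:admissible}
	We say that $Z$ is \emph{admissible} if the following conditions hold.
	\begin{enumerate}
		\item[(a)] $Z$ is $\CAT(0)$, and all its links are simply connected.
		\item[(b)] Around each point on a mirror,
			$Z$ is a manifold with complex coordinates $(u, w)$
			in which the union of the mirrors is one of the following:
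			one line;
			two lines through the origin;
			four lines through the origin;
			three curves $u = c_{j} w^{2}$ with distinct $c_{j} \in \bbC$.
		\item[(c)] Each local branch in (b) defines a circle in the link.
			These circles are at mutual distance at least $\pi / 2$,
			and each of them contains every geodesic of length less than $\pi$ with both endpoints on it.
	\end{enumerate}
\end{definition}

\begin{lemma}
\label{lem:base}
	The space $X_{k - 1}$ is admissible.
\end{lemma}

\begin{proof}
	Condition (a) is clear for $k = 2$.
	For $k = 3$,
	it is Proposition~\ref{prop:CAT0} below for $X_{2}$,
	which also determines the links of $X_{2}$.
	Let $q$ be a point on a mirror.
	If $q$ is not over $V$,
	or if $k = 2$ and $q$ has type $(2, 3)$,
	then we see one line or two orthogonal lines in the flat $\bbC^{2}$,
	and (b) and (c) hold.

	Otherwise $q$ has type $(j, k)$ with $j < k$.
	Take unitary coordinates in $\bbC^{2}$ in which the two lines of $\calL_{j}$ are the axes
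	and those of $\calL_{k}$ are the two diagonals.
	Near $q$,
	the map $X_{k - 1} \to \bbC^{2}$ is $(u, w) \mapsto (u^{2}, w^{2})$,
	and the mirrors are the four lines $u^{2} = \pm w^{2}$.
	Metrically,
	$X_{k - 1}$ is locally the product of two cones of angle $4 \pi$,
	and each of these four lines is the graph of an isometry between the factors.
	Such a graph is convex,
	which gives the second half of (c).
	Consider a shortest arc in the link between two different circles.
	If it meets the circle of an axis,
	its length is at least $\pi / 4 + \pi / 4$.
	If not,
	it projects to a local geodesic of the round $S^{3}$.
	This local geodesic either joins the circles of two orthogonal lines,
	or leaves one such circle and returns to it.
	Its length is at least $\pi / 2$ in both cases.
\end{proof}

\begin{lemma}
\label{lem:double-cover}
	Let $Z$ be admissible and $D$ a mirror of $Z$.
	Then $D$ is convex and has only one branch at each of its points.
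	There is a double cover $Z_{D} \to Z$ branched exactly along $D$,
	the map $X_{k} \to Z$ lifts to $Z_{D}$,
	and $Z_{D}$ is admissible.
\end{lemma}

\begin{proof}
	By (c),
	every local branch of $D$ is locally convex.
	Separating the branches of $D$,
	we get a complete connected surface with a local isometric embedding into $Z$.
	The first assertion now follows from (P2).

	Thus $D$ is a closed connected locally flat submanifold of codimension two in the manifold part of $Z$.
	Since $Z$ is contractible,
	the Thom isomorphism gives
	\begin{equation*}
		H^{1}(Z \setminus D; \bbF_{2})
		\cong H^{2}(Z, Z \setminus D; \bbF_{2})
		\cong H^{0}(D; \bbF_{2})
		= \bbF_{2},
	\end{equation*}
	and the generator is non-zero on a meridian of $D$.
	This defines $Z_{D}$.
	The subgroup of $\pi_{1}(Y)$ defining $X_{k}$ is generated by conjugates of small loops around lines,
	and each of these winds an even number of times around $D$.
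	Hence $X_{k} \to Z$ lifts to $Z_{D}$.
	We fix one lift.

	Theorem~\ref{thm:Gromov} shows that $Z_{D}$ is $\CAT(0)$.
	Nothing changes locally away from $D$.
	At a point of $D$,
	the cover is obtained by taking a square root of a local equation of $D$,
	so it is again a manifold,
	and the preimage of $D$ is no longer a mirror.
	One line leaves no branch,
	and two lines leave one.
	Four lines $w = 0$ and $u = c_{j} w$ leave the three curves $u = c_{j} w^{2}$.
	For three such curves,
	we may assume that $D$ is $u = 0$,
	and the other two become the four lines $u^{2} = c_{j} w^{2}$.
	This proves (a) and (b).

	To prove (c) at a point of $D$,
	let $\sigma$ be a geodesic of length less than $\pi$ in the new link
	with both endpoints on circles of mirrors.
	These circles are at distance at least $\pi / 2$ from the circle of $D$,
	so $\sigma$ does not meet the latter.
	Hence $\sigma$ projects to a local geodesic of the old link,
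	which is a geodesic because that link is $\CAT(1)$.
	If its endpoints lie on the same old circle,
	then it is contained in this circle,
	and $\sigma$ is contained in a single new circle.
	Otherwise the endpoints of $\sigma$ lie on different circles,
	and its length is at least $\pi / 2$.
	Both halves of (c) follow.
\end{proof}

We call the passage from $Z$ to $Z_{D}$ \emph{doubling along $D$}.

\subsection{Unfolding and straightening}

\begin{lemma}
\label{lem:unfolding}
	Let $Z$ be admissible, $q \in X_{k}$, and $K \subset \Lk(q)$ compact.
	After finitely many doublings,
	each along a mirror through the image of $q$,
	we reach an admissible $Z'$ such that $\Lk(q) \to \Lk(q_{Z'})$ preserves distances on $K$.
	Moreover,
	$\Lk(q)$ is the universal cover of $\Lk(q_{Z})$,
	regarded as an orbifold with order two along the circles of the mirrors.
\end{lemma}

\begin{proof}
	Let $\widetilde{L}$ be this universal orbifold cover and $\Pi$ its deck group.
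	Then $\widetilde{L}$ is a locally finite complex on which $\Pi$ acts properly by isometries.
	Each of the links in question is the quotient of $\widetilde{L}$ by a subgroup of $\Pi$,
	and the subgroup for $\Lk(q)$ is contained in all the others.
	It suffices to find a sequence of doublings
	for which these subgroups $\Pi_{0} \supset \Pi_{1} \supset \cdots$ have trivial intersection.
	Indeed,
	it then follows that $\Lk(q) = \widetilde{L}$.
	Only finitely many elements of $\Pi$ move a point of $K$ to within $\diam K$ of $K$,
	so the projection to $\widetilde{L} / \Pi_{l}$ preserves distances on $K$ for large $l$.

	If no mirror passes through $q_{Z}$,
	then $\Pi$ is trivial by (a).
	In the cases of one or two lines,
	one or two doublings make the subgroup trivial.
	The case of three curves becomes that of four lines after one doubling.
	For four lines,
	we have
	\begin{equation*}
		\Pi
		= \langle r_{1}, r_{2}, r_{3}, r_{4} \mid r_{j}^{2} = 1, \ h = r_{1} r_{2} r_{3} r_{4} \text{ is central} \rangle,
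	\end{equation*}
	where $h$ is the class of a Hopf fiber.
	The quotient $\Pi / \langle h \rangle$ is the orbifold group of a sphere with four points of order two.
	We identify it with the group generated by the point reflections of $\bbR^{2}$ with centers in $\bbZ^{2}$.
	The four lines correspond to the four cosets of $2 \bbZ^{2}$.

	Double successively along the first two lines.
	Locally this is the map $(u, w) \mapsto (u^{2}, w^{2})$.
	We again have four lines,
	two over the third and two over the fourth,
	and the new Hopf fiber is $h^{2}$.
	Next double along the two lines over the third one.
	We are left with four lines,
	all over the fourth one,
	and with Hopf fiber $h^{4}$.
	The resulting subgroup $\Pi_{1}$ meets $\langle h \rangle$ in $\langle h^{4} \rangle$.
	Its image in $\Pi / \langle h \rangle$ is generated by the reflections with centers in a coset $a_{1} + 2 \bbZ^{2}$,
	which we can choose freely by renumbering the lines.

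	Repeating this,
	we obtain subgroups $\Pi_{l}$ with $\Pi_{l} \cap \langle h \rangle = \langle h^{4^{l}} \rangle$
	whose images are generated by the reflections with centers in $a_{l} + 2^{l} \bbZ^{2}$,
	for any prescribed nested sequence of cosets.
	Choose the cosets to have empty intersection.
	The image of $\bigcap_{l} \Pi_{l}$ then contains no reflection and no non-zero translation.
	Hence $\bigcap_{l} \Pi_{l} = \bigcap_{l} \langle h^{4^{l}} \rangle$ is trivial.
\end{proof}

\begin{proposition}
\label{prop:CAT0}
	The space $X_{k}$ is $\CAT(0)$.
	Its links are the universal orbifold covers of those of $X_{k - 1}$,
	and so they are simply connected.
	The links of $X_{2}$ and $X_{3}$ at points of type $(1, 2)$ are unbounded.
\end{proposition}

\begin{proof}
	Apply Lemma~\ref{lem:unfolding} to $Z = X_{k - 1}$.
	Every geodesic triangle in a link of $X_{k}$ is mapped isometrically into a link of an admissible space,
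	which is $\CAT(1)$.
	Hence the links of $X_{k}$ are $\CAT(1)$,
	and (P2) applies.
	At a point of type $(1, 2)$,
	the group $\Pi$ is infinite for $k = 2$,
	and the link does not change from $X_{2}$ to $X_{3}$.
\end{proof}

The next lemma is the way in which we use towers.

\begin{lemma}
\label{lem:straightening}
	Let $[v, p]$ be a geodesic in $X_{k}$ with initial direction $\eta$.
	Let $\calZ$ be a non-empty class of admissible spaces with the following property:
	\begin{enumerate}
		\item[$(\ast)$] if $Z \in \calZ$ and a mirror $D$ of $Z$ contains a point $q \neq v_{Z}$
			with $\xi_{v_{Z}}(q) = \eta_{Z}$,
			then $Z_{D} \in \calZ$.
	\end{enumerate}
	Then there exists $Z \in \calZ$ in which the image of $[v, p]$ is a geodesic.
	In particular,
	$\xi_{v_{Z}}(p_{Z}) = \eta_{Z}$.
\end{lemma}

\begin{proof}
	By (P1),
	there are points $v = q_{0}, q_{1}, \dots, q_{m} = p$ on $[v, p]$
	such that each $[q_{j}, q_{j + 1}]$ is contained in a simplex.
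	The image of each such segment is a geodesic in every admissible space.
	Suppose that the image of $[v, q_{j}]$ is a geodesic in $Z \in \calZ$,
	where $1 \leq j < m$.
	By (P4),
	this remains true after any doubling.
	Hence $(\ast)$ allows us to double repeatedly along mirrors through the image of $q_{j}$ without leaving $\calZ$.
	By Lemma~\ref{lem:unfolding},
	we can do so until the two directions of the path at that point are at distance at least $\pi$.
	The image of $[v, q_{j + 1}]$ is then a local geodesic,
	and so a geodesic.
	The lemma follows by induction on $j$.
\end{proof}

\section{Angle estimates}
\label{section:angles}

Fix a positive integer $R$,
and set
\begin{equation*}
	W = \{ (x, y) \in \bbC^{2} \mid \lvert x \rvert < R, \ \lvert y \rvert < R \}.
\end{equation*}
Let $\wtW \subset B \subset X_{3}$ be a connected component of $\Phi^{- 1}(W)$,
and fix a $0$-simplex $o \in \wtW$.
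We write $W_{Z}$ and $o_{Z}$ for the images of $\wtW$ and $o$ in a branched cover $Z$ below $X_{3}$.
We call a point of $X_{2}$ or $X_{3}$ \emph{remote}
if it lies over a point of type $(1, 2)$
and the two lines of $\calL_{2}$ through that point are disjoint from $\overline{W}$.

The following observation will be used twice.
Let $F \subset Z$ be a contractible set containing $W_{Z}$,
and let $D$ be a mirror disjoint from $F$.
Then $Z_{D} \to Z$ is a trivial covering over $F$.
The connected set $W_{Z_{D}}$ lies in one of the two copies of $F$,
and each geodesic contained in $F$ lifts to a geodesic in either copy.

\begin{proposition}
\label{prop:angle-2}
	If $v \in X_{2}$ is remote,
	then $\diam \xi_{v}(W_{X_{2}}) \leq 4 \pi$.
\end{proposition}

\begin{proof}
	We use Section~\ref{section:towers} with $k = 2$.
	Call an admissible $Z$ \emph{good}
	if the convex hull $K_{Z}$ of $W_{Z}$ is mapped into $\overline{W} \subset \bbC^{2}$.
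	No point of $\Theta$ lies on the circle $\lvert x \rvert = R$.
	Hence each component of the preimage of the disk $\lvert x \rvert \leq R$ in $\Sigma$ is locally convex,
	and so convex.
	This shows that $X_{1} = \Sigma \times \Sigma$ is good.
	If $Z$ is good and a mirror $D$ is disjoint from $K_{Z}$,
	then the two copies of $K_{Z}$ in $Z_{D}$ are convex,
	and so $Z_{D}$ is good.
	Since $v$ is remote,
	we also have
	\begin{equation}
	\label{eq:remote}
		\text{if $Z$ is good, then neither $v_{Z}$ nor any mirror through it meets $K_{Z}$.}
	\end{equation}

	Suppose that there are $p, p' \in W_{X_{2}}$ whose directions
	$\eta = \xi_{v}(p)$ and $\eta' = \xi_{v}(p')$ are more than $4 \pi$ apart.
	By Lemma~\ref{lem:unfolding} and \eqref{eq:remote},
	there is a good $Z$ with $d(\eta_{Z}, \eta'_{Z}) > 4 \pi$.
	Among all such spaces,
	choose $Z_{0}$ for which $d(v_{Z}, o_{Z})$ is maximal.
	This is possible by (P1),
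	since these distances are bounded by the distance in $X_{2}$.
	Interchanging $p$ and $p'$ if necessary,
	we may assume that $\eta_{Z_{0}}$ is at distance more than $2 \pi$ from $\xi_{v_{Z_{0}}}(o_{Z_{0}})$.

	Let $\calZ$ be the class of good spaces lying between $X_{2}$ and $Z_{0}$,
	and take $Z \in \calZ$.
	By (P4) and the maximality,
	$d(v_{Z}, o_{Z}) = d(v_{Z_{0}}, o_{Z_{0}})$.
	Thus $[v_{Z}, o_{Z}]$ projects onto $[v_{Z_{0}}, o_{Z_{0}}]$,
	and $\eta_{Z}$ is at distance more than $2 \pi$ from $\xi_{v_{Z}}(o_{Z})$.
	Since $K_{Z}$ is convex and contains $o_{Z}$ but not $v_{Z}$,
	(P3) gives
	\begin{equation}
	\label{eq:far-from-hull}
		d(\eta_{Z}, \xi_{v_{Z}}(c)) > \pi \qquad \text{for all $c \in K_{Z}$.}
	\end{equation}

	We check $(\ast)$.
	Let $D$ be a mirror of $Z$ containing a point $q$ with $\xi_{v_{Z}}(q) = \eta_{Z}$.
	If $D$ contained a point $c \in K_{Z}$,
	then \eqref{eq:far-from-hull} and the convexity of $D$ would give $v_{Z} \in [q, c] \subset D$,
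	contrary to \eqref{eq:remote}.
	Hence $D$ is disjoint from $K_{Z}$,
	and $Z_{D} \in \calZ$.
	Lemma~\ref{lem:straightening} now yields $Z \in \calZ$ with $\xi_{v_{Z}}(p_{Z}) = \eta_{Z}$.
	As $p_{Z} \in K_{Z}$,
	this contradicts \eqref{eq:far-from-hull}.
\end{proof}

We have no control of the convex hull of $W_{X_{2}}$.
In the second step we therefore replace it by a cone with vertex $v$.

\begin{proposition}
\label{prop:angle-3}
	If $v \in X_{3}$ is remote,
	then $\diam \xi_{v}(\wtW) \leq 6 \pi$.
\end{proposition}

\begin{proof}
	We use Section~\ref{section:towers} with $k = 3$.
	No line of $\calL_{3}$ passes through a point of type $(1, 2)$.
	Hence no mirror of an admissible $Z$ contains $v_{Z}$,
	and we can identify $\Lk(v_{Z})$ with $\Lk(v)$ by Lemma~\ref{lem:unfolding}.
	Set
	\begin{equation*}
		U_{Z} = \xi_{v_{Z}}(W_{Z}) \subset \Lk(v),
		\qquad
		F_{Z} = \bigcup_{c \in W_{Z}} [v_{Z}, c].
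	\end{equation*}
	The set $F_{Z}$ is contractible.
	By Proposition~\ref{prop:angle-2},
	$\diam U_{Z} \leq 4 \pi$ for $Z = X_{2}$.
	Among the admissible spaces with $\diam U_{Z} \leq 4 \pi$,
	choose $Z_{0}$ for which $d(v_{Z}, o_{Z})$ is maximal.
	Let $\calZ$ be the class of admissible $Z$ with
	$U_{Z} = U_{Z_{0}}$ and $d(v_{Z}, o_{Z}) = d(v_{Z_{0}}, o_{Z_{0}})$.

	Suppose that $\diam \xi_{v}(\wtW) > 6 \pi$.
	Then there is $p \in \wtW$ whose direction $\eta = \xi_{v}(p)$ is at distance more than $\pi$ from $U_{Z_{0}}$.
	We check $(\ast)$ for $[v, p]$.
	Let $Z \in \calZ$,
	and let $D$ be a mirror containing a point $q$ with $\xi_{v_{Z}}(q) = \eta$.
	Since $D$ is convex and does not contain $v_{Z}$,
	it is disjoint from $F_{Z}$ by (P3).
	Write $Z' = Z_{D}$.
	If $W_{Z'}$ lies in the copy of $F_{Z}$ that contains $v_{Z'}$,
	then the geodesics from $v_{Z'}$ to $W_{Z'}$ are lifts of those in $Z$,
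	and $Z' \in \calZ$.

	Assume that $W_{Z'}$ lies in the other copy.
	Then,
	for every $c \in W_{Z'}$,
	the geodesic $[v_{Z'}, c]$ meets the preimage of $D$.
	Otherwise it would project to a geodesic,
	necessarily contained in $F_{Z}$,
	and so it would stay in one copy.
	The part of $[v_{Z'}, c]$ before its first meeting with the preimage of $D$
	projects to a geodesic from $v_{Z}$ to $D$.
	Hence $U_{Z'} \subset \xi_{v_{Z}}(D)$,
	and $\diam U_{Z'} \leq \pi$ by (P3).
	Moreover,
	the image of $[v_{Z'}, o_{Z'}]$ meets $D$,
	so it differs from $[v_{Z}, o_{Z}]$ and is strictly longer.
	This contradicts the choice of $Z_{0}$.

	Thus $(\ast)$ holds.
	Lemma~\ref{lem:straightening} yields $Z \in \calZ$ with
	$\eta = \xi_{v_{Z}}(p_{Z}) \in U_{Z} = U_{Z_{0}}$,
	which contradicts the choice of $p$.
\end{proof}

It remains to compare angles in $X_{3}$ with the topology of the closed ball $\overline{B}$.

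\begin{lemma}
\label{lem:comparison}
	There exists $r > 0$ such that,
	for all $z, z' \in B$,
	every point within hyperbolic distance one of the hyperbolic segment from $z$ to $z'$
	lies within $d$-distance $r$ of the geodesic $[z, z']$ of $X_{3}$.
\end{lemma}

\begin{proof}
	We use the following result of Kapovich and Rafi~\cite[Proposition 2.5]{KR14},
	which is stated for graphs and carries over to geodesic spaces by passing to nets.
	Let $f$ be a Lipschitz map with dense image from a Gromov hyperbolic geodesic space to a geodesic space.
	Assume that there are $\epsilon, M > 0$ such that
	the image of a geodesic from $z$ to $z'$ has diameter at most $M$ whenever $d(f(z), f(z')) \leq \epsilon$.
	Then the image of any geodesic is at uniformly bounded Hausdorff distance
	from a geodesic with the same endpoints.

	The inclusion $(B, d_{B}) \to (X_{3}, d)$ is Lipschitz by \eqref{eq:Lipschitz}.
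	The ends of $B / G_{0} = (\bbC^{2} \setminus V) / \bbZ[i]^{2}$ are at the same time
	the cusps of $G_{0}$ and the punctures at the points of $V$.
	Hence each point of $X_{3} \setminus B$ has a bounded open neighborhood whose intersection with $B$ is a horoball.
	A $G_{0}$-invariant choice of these neighborhoods and the hyperbolic unit balls
	form an invariant open cover of $X_{3}$ by sets of uniformly bounded diameter.
	It has a positive Lebesgue number because $X_{3} / G_{0}$ is compact.
	Since balls and horoballs are convex for $d_{B}$,
	the hypothesis above is satisfied.
\end{proof}

\begin{lemma}
\label{lem:two-open-sets}
	Let $v \in X_{3}$ lie over a point of type $(1, 2)$.
	There are open subsets $N_{1}$ and $N_{2}$ of $\overline{B}$,
	both meeting $S^{3}$,
	such that $d(\xi_{v}(z_{1}), \xi_{v}(z_{2})) > 6 \pi$
	for all $z_{1} \in N_{1} \cap B$ and $z_{2} \in N_{2} \cap B$.
\end{lemma}

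\begin{proof}
	Fix $z_{0} \in B$.
	Since $X_{3}$ is unbounded,
	we can take $a \in B$ with $d(z_{0}, a) > d(z_{0}, v) + r$.
	The endpoint of the hyperbolic ray from $z_{0}$ through $a$ has an open neighborhood $N_{1}$ in $\overline{B}$
	such that the hyperbolic segment from $z_{0}$ to any $z \in N_{1} \cap B$ passes within distance one of $a$.
	For such $z$,
	Lemma~\ref{lem:comparison} gives
	\begin{equation*}
		d(z_{0}, a) + d(a, z) - 2 r
		\leq d(z_{0}, z)
		\leq d(z_{0}, v) + d(v, z).
	\end{equation*}
	If $v \in [a, z]$,
	then $d(a, z) - d(v, z) = d(a, v) \geq d(z_{0}, a) - d(z_{0}, v)$,
	and we obtain $d(z_{0}, a) \leq d(z_{0}, v) + r$.
	This contradicts the choice of $a$.
	Hence $d(\xi_{v}(a), \xi_{v}(z)) < \pi$ by (P3).

	The stabilizer of $v$ in $G$ acts cocompactly on $\Lk(v)$,
	which is unbounded by Proposition~\ref{prop:CAT0}.
	Thus some element $g$ of it moves $\xi_{v}(a)$ by more than $8 \pi$,
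	and we may set $N_{2} = g N_{1}$.
\end{proof}

\section{Proof of main theorems}
\label{section:proof-of-main-theorems}

Let $H_{R}$ be the stabilizer of $\wtW$ in $G$.
It is the image of $\pi_{1}(W \cap Y)$ under the monodromy of $\Phi$.
Only finitely many lines meet $W$,
so $W \cap Y$ is semi-algebraic and $H_{R}$ is finitely generated.
By Selberg's lemma,
$H_{R}$ has a torsion-free subgroup $\Gamma_{R}$ of finite index,
which is also finitely generated.

\begin{proof}[Proof of Theorem~\ref{thm:holes}]
	We begin with (2).
	Fix $v \in X_{3}$ over $(1 / 2, 1 / 2)$,
	and let $N_{1}$ and $N_{2}$ be as in Lemma~\ref{lem:two-open-sets}.
	Take an integer $m > 4 R$ and an element $\tau \in G_{0}$ covering the translation by $(0, m)$.
	Let $O_{1}, \dots, O_{6}$ be the sets
	\begin{equation*}
		\tau^{j} (N_{l} \cap S^{3}) \qquad (j = 0, 1, 2; \ l = 1, 2).
	\end{equation*}
	Suppose that $g \in G_{0}$ covers the translation by $(a, b)$.
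	The two lines of $\calL_{2}$ through the image of $g \tau^{j} v$ are
	\begin{equation*}
		y - x = b - a + j m,
		\qquad
		y + x = 1 + a + b + j m.
	\end{equation*}
	Each right-hand side has modulus at most $2 R$ for at most one $j$.
	Hence $g \tau^{j} v$ is remote for some $j \in \{0, 1, 2\}$.
	By Proposition~\ref{prop:angle-3} and Lemma~\ref{lem:two-open-sets},
	$\wtW$ cannot meet both $g \tau^{j} N_{1}$ and $g \tau^{j} N_{2}$.
	Since $\wtW$ contains the orbit $\Gamma_{R} o$,
	its closure in $\overline{B}$ contains $\Lambda_{\Gamma_{R}}$.
	This proves (2).

	We turn to (1).
	Define a $\Gamma_{R}$-invariant function $f$ on $B$ by
	\begin{equation*}
		f(z) = R - \max \{ \lvert x \rvert, \lvert y \rvert \}
		\quad \text{if $z \in \wtW$ and $\Phi(z) = (x, y)$},
	\end{equation*}
	and $f = 0$ outside $\wtW$.
	By \eqref{eq:Lipschitz},
	$f$ is Lipschitz with a constant independent of $R$.
	The hyperbolic volume defines a measure $\nu$ on $B / G = \bbC^{2} \setminus V$.
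	It is invariant under $\bbZ[i]^{2}$,
	and a fundamental domain has finite positive mass because $G_{0}$ is a lattice.
	Thus the $\nu$-measures of $W$ and of the concentric bidisk of radius $R / 2$
	are both comparable to $R^{4}$ for large $R$.
	Since $\wtW / H_{R} = W \setminus V$,
	we get
	\begin{equation*}
		\int_{B / \Gamma_{R}} \lvert \nabla f \rvert^{2} \leq C_{1} [H_{R} : \Gamma_{R}] R^{4},
		\qquad
		C_{2} [H_{R} : \Gamma_{R}] R^{6} \leq \int_{B / \Gamma_{R}} f^{2} < \infty,
	\end{equation*}
	where $C_{1}, C_{2} > 0$ are independent of $R$.
	The manifold $B / \Gamma_{R}$ is complete,
	so $f$ can be used as a test function,
	and $\lambda_{0}(\Gamma_{R}) \leq C_{1} C_{2}^{- 1} R^{- 2}$.
	For large $R$,
	\eqref{eq:bottom-of-spectrum} first gives $\delta_{\Gamma_{R}} \geq 2$,
	and then
	\begin{equation*}
		2 (4 - \delta_{\Gamma_{R}})
		\leq \delta_{\Gamma_{R}} (4 - \delta_{\Gamma_{R}})
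		\leq C_{1} C_{2}^{- 1} R^{- 2}.
	\end{equation*}
	Enlarging the constant to cover the remaining values of $R$,
	we obtain (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:no-gap}]
	We may assume that $\varepsilon < 1$.
	Take $\Gamma = \Gamma_{R}$ with $C R^{- 2} < \varepsilon$.
	Theorem~\ref{thm:holes}(1) gives $\delta_{\Gamma} > 4 - \varepsilon$.
	In particular $\Gamma$ is non-elementary,
	and \eqref{eq:delta-and-dimension} holds.
	Theorem~\ref{thm:holes}(2) and Proposition~\ref{prop:dimension} give $\dim_{H} \Lambda_{\Gamma} < 4$.
	The four-dimensional Hausdorff measure of the Carnot distance is a multiple of the standard measure on $S^{3}$,
	so $\Lambda_{\Gamma}$ is a null set.
\end{proof}

\section{Concluding remarks}
\label{section:concluding-remarks}

Combining the groups in Theorem~\ref{thm:no-gap},
we see that the existence of $M_{\Gamma}$ does not even force $\delta_{\Gamma} < 4$.

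\begin{proposition}
\label{prop:exponent-four}
	There exists a torsion-free discrete subgroup $\Gamma$ of $PU(2, 1)$
	with $\Lambda_{\Gamma} \neq S^{3}$ and $\delta_{\Gamma} = 4$.
\end{proposition}

\begin{proof}
	Take pairwise disjoint open subsets $A_{0}, A_{1}, A_{2}, \dots$ of $\overline{B}$,
	each meeting $S^{3}$.
	A point of the domain of discontinuity of $\Gamma_{R}$ has a neighborhood $N$ in $\overline{B}$
	that is disjoint from its translates by the non-trivial elements of $\Gamma_{R}$.
	A suitable loxodromic element maps $\overline{B} \setminus N$ into $A_{R}$.
	After conjugating $\Gamma_{R}$ by it,
	every non-trivial element of $\Gamma_{R}$ maps $\overline{B} \setminus A_{R}$ into $A_{R}$.
	By the ping-pong lemma,
	these conjugates generate their free product $\Gamma$,
	and every non-trivial element of $\Gamma$ moves $A_{0}$ off itself.
	Hence $\Gamma$ is discrete and torsion-free,
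	and $A_{0}$ is disjoint from $\Lambda_{\Gamma}$.
	Finally,
	$\delta_{\Gamma} \geq \sup_{R} \delta_{\Gamma_{R}} = 4$.
\end{proof}

The groups in Theorem~\ref{thm:no-gap} cannot be algebraically simple.
By Bowen's theorem~\cite{Bow15} and Cheeger's inequality,
$\lambda_{0}$ has a uniform positive lower bound
on the discrete subgroups of $PU(2, 1)$ that are free groups or surface groups.
The proof of Theorem~\ref{thm:holes} shows that $\lambda_{0}(\Gamma_{R}) \to 0$.
Hence $\Gamma_{R}$ is of neither kind for large $R$.

Two questions are left open by our method.
The first is whether $\Gamma_{R}$ is geometrically finite.
Proposition~\ref{prop:angle-3} controls $\wtW$ as seen from the remote cusps,
but it says nothing about the cusps lying over $W$,
and geometric finiteness would require controlling those as well.
The second is whether Theorem~\ref{thm:no-gap} has an analog in $PU(n + 1, 1)$ for $n \geq 2$,
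which is the setting of the vanishing theorems in~\cite{Tak23}.
Our argument depends on an arrangement that can be unfolded one orthogonal family at a time,
and we do not know a ball quotient of this kind in higher dimensions.

\end{document}
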